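\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\im}{im}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathfrak{p}}

\title{Word values in arithmetic groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Waring type problems in group theory ask how many values of a given word are needed to express every element of a group. They have been studied for finite, algebraic, compact and arithmetic groups; see \cite{LST1}, \cite{LST2}, \cite{HLS}, \cite{AGKS}, \cite{AM}, \cite{Gv} and the book \cite{Se}.

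By a word we mean an element $w$ of the free group $F_d$ on $x_1,\ldots,x_d$. For a group $\Gamma$, the set $w(\Gamma)$ of values of $w$ consists of the images of $w$ under all homomorphisms $F_d\to\Gamma$. We call $w$ a \emph{non-power} if it is not of the form $u^k$ with $k\ge2$. Every non-trivial word is a power of a non-power.

Fix $w\neq1$. Larsen, Shalev and Tiep proved that two values of $w$ suffice in all large finite simple groups \cite{LST1}, and that for quasisimple groups the correct number is three \cite{LST2}. Avni, Gelander, Kassabov and Shalev \cite{AGKS} showed that three values suffice in $G(\Z_p)$ when $G$ is semisimple and simply connected and $p$ is large. Their proof lifts solutions from the residue field, and so says nothing about the discrete group $G(\Z)$. For $\SL_n(\Z)$ with $n$ large, Dennis and Vaserstein \cite{DV} proved that six commutators are enough, and Avni and Meiri \cite{AM} proved that an arbitrary word has width at most $87$. For other Chevalley groups over number rings, Gvozdevsky \cite{Gv} bounded the width of every word in terms of the root system and the degree of the field.

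Here we solve the Waring problem for arithmetic Chevalley groups of large rank. Let $O$ be the ring of $S$-integers in a global field, for example $\Z$ or $\F_q[t]$, and let $G$ be a simple, simply connected Chevalley group. We prove that
\[
w(G(O))^3=G(O)
\]
as soon as the rank of $G$ exceeds a bound which depends only on $w$. The three factors may even be values of three different words (Theorem~\ref{thm:three}). The number three is optimal, already for $\SL_n(\Z)$ and $\Sp_{2n}(\Z)$ (Proposition~\ref{prop:sharp}). If $w$ is a non-power, we show that $w(\SL_n(O))^2=\SL_n(O)$ for large $n$ (Theorem~\ref{thm:two}), and this is optimal as well.

These results come from a theorem on single values. For a non-power $w$ there is $\varepsilon>0$ such that $g\in\SL_n(O)$ is itself a value of $w$ whenever its eigenspaces modulo every prime have dimension at most $\varepsilon n$ (Theorem~\ref{thm:one}). For instance, all large companion matrices of determinant one are values of $w$. The same theorem shows that the product of any three similarity classes with small eigenspaces is all of $\SL_n(O)$ (Theorem~\ref{thm:classes}), and this is what allows us to pass to the symplectic and spin groups.

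We use no character theory, and no result on word maps of finite simple groups. In Section~\ref{sec:graphs} we construct permutation representations of $F_d$ which can be twisted so that the image of $w$ changes by a prescribed matrix on a positive proportion of the coordinates. Twisting permutation representations by cochains was used by Schneider and Thom \cite{ST} to approximate matrices by word values in the rank metric; our twists are non-commutative and give exact solutions. In Section~\ref{sec:nonpower} we show that every matrix with small eigenspaces is obtained in this way. Section~\ref{sec:general} treats arbitrary words and groups.

Throughout, $O$ is a ring of $S$-integers in a global field, where $S$ is a finite non-empty set of places containing the archimedean ones. No constant depends on $O$. We use that $O$ is a Dedekind domain with finite residue fields. In particular it has stable rank at most two, and stably free $O$-modules are free. The only deep input is bounded generation, which goes back to Carter and Keller \cite{CK} and Tavgen \cite{Ta}. We need the uniform version of Kunyavski\u\i, Plotkin and Vavilov \cite[Theorem A]{KPV}:
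\begin{itemize}
\item[(BG)] For every reduced irreducible root system $\Phi$ of rank at least two there is $L(\Phi)$ such that, for every $O$, each element of the simply connected Chevalley group of type $\Phi$ over $O$ is a product of at most $L(\Phi)$ root elements.
\end{itemize}

\section{Twisted Permutation Representations}\label{sec:graphs}

In this section and the next, matrices act on row vectors, and permutations are identified with their matrices. Two matrices are \emph{similar} if they are conjugate in $\GL_n(O)$.

Let $w_1,\ldots,w_r\in F_d$, $d\ge2$, be cyclically reduced words of lengths $\ell_1,\ldots,\ell_r$, each beginning with one of the letters $x_1,\ldots,x_d$. Put $\ell=\sum\ell_i$. A \emph{position} of $w_i$ is a pair $\tau=(i,j)$ with $j\in\Z/\ell_i\Z$. We write $a(\tau)$ for the $(j+1)$-st letter of $w_i$, and set $\tau+1=(i,j+1)$ and $\tau_i=(i,0)$. Each position gives two infinite reduced words,
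\[
a(\tau)a(\tau+1)\cdots\qquad\text{and}\qquad a(\tau-1)^{-1}a(\tau-2)^{-1}\cdots,
\]
so we get a list of $2\ell$ infinite words. We say that $w_1,\ldots,w_r$ are \emph{separated} if, for each $i$, every entry of the list coming from $w_i$ differs from all other entries within its first $\ell_i+1$ letters.

Only two examples will be needed. One is the triple $x_1,x_2,x_1x_2$. The other is a single non-power $w$, which is separated because the $2\ell$ cyclic rotations of $w$ and $w^{-1}$ are distinct.

\begin{proposition}\label{prop:perm}
Let $w_1,\ldots,w_r$ be separated and let $K\ge1$. There is an integer $C$ such that, for every $n\ge C^2$, there are even permutations $\sigma_1,\ldots,\sigma_r$ and subsets $\Omega_1,\ldots,\Omega_r$ of $\{1,\ldots,n\}$ with the following properties.

(i) Every cycle of $\sigma_i$ has length at most $C$ and meets $\Omega_i$, and at least $n/C$ of the cycles are fixed points.

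(ii) If, for each $i$, $A_i$ is a product of $K$ commutators in $\SL(O^{\Omega_i})$, then there is a homomorphism $\rho:F_d\to\SL_n(O)$ such that $\rho(w_i)$ is similar to $(A_i\oplus1)\sigma_i$ for all $i$.
\end{proposition}

The proof uses labelled graphs, as in \cite{Sta}. By a \emph{graph} we mean a directed graph with edges labelled by $x_1,\ldots,x_d$, in which at most one edge with a given label enters, and at most one leaves, each vertex. It is \emph{complete} if ``at most one'' can be replaced by ``exactly one''; then $F_d$ acts on its vertices. A path reads $x^{-1}$ when it crosses an $x$-edge backwards.

A \emph{state} is a pair $(v,\tau)$ of a vertex and a position. If $a(\tau)$ can be read from $v$ to $v'$ along an edge $e$, we have a \emph{step} from $(v,\tau)$ to $(v',\tau+1)$, which we denote by $[e,\tau]$. Thus an $x$-edge $e$ has one step $[e,\tau]$ for each $\tau$ with $a(\tau)=x^{\pm1}$. At most one step enters, and at most one leaves, each state. A \emph{track} is a sequence of consecutive steps, and a \emph{circuit} is a cycle of steps. A track involves the positions of a single word, and its underlying path never backtracks. In a finite complete graph, the circuits correspond to the cycles of the permutations $w_1,\ldots,w_r$. Separation will be used in the following form.
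\begin{itemize}
\item[$(*)$] If a track of $w_i$ has more than $\ell_i$ steps, then no other track runs along the same path, and no track runs along the reverse path.
\end{itemize}

Our first lemma says that the steps across a set of edges can be joined to one another at will. Let $E$ be a finite set of labelled edges, not yet placed in a graph. Some edges $e\in E$ are declared to be \emph{looped}, each for one index $i$ such that $a(\tau_i)$ is the label of $e$, and then the step $[e,\tau_i]$ is called \emph{closed}. All other steps $[e,\tau]$ with $e\in E$ are \emph{open}.

\begin{lemma}\label{lem:wire}
Suppose we are given disjoint sequences of distinct open steps, each sequence involving the positions of a single word. Then $E$ embeds in a finite graph $Y$ so that:

(a) Consecutive terms $[e,\tau]$, $[e',\tau']$ of a sequence are joined by a track which crosses no edge of $E$, and whose length depends only on $\tau$ and $\tau'$.

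(b) Each closed step $[e,\tau_i]$ lies on a circuit of length $\ell_i$ whose other steps cross no edge of $E$. There are no other circuits in $Y$.
\end{lemma}

\begin{proof}
For each $e\in E$ take a separate complete graph $\Gamma_e$ containing $e$. If $e$ is not looped, $\Gamma_e$ is the Cayley tree of $F_d$. If $e$ is looped for $i$, it is the Schreier graph of $\langle w_i\rangle$. This is a cycle spelling $w_i$ with trees attached, and we take $e$ to be the first edge of the cycle, so that the cycle carries a circuit through $[e,\tau_i]$.

Extend an open step $[e,\tau]$ to a two-sided infinite track in $\Gamma_e$. This track crosses $e$ only once. Otherwise it would follow the cycle for more than $\ell_i$ steps, and by $(*)$ it would be the circuit above, whose only step across $e$ is closed. So the parts of the track before and after $[e,\tau]$ are rays in the forest $\Gamma_e\setminus\{e\}$. Two such rays with infinitely many common vertices share a tail, and then by $(*)$ they are the same half of the same track.

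Let $Y_e$ consist of $e$, the cycle if there is one, and the first $R$ edges of each ray. We choose $R$, independent of $e$, so large that the far ends of the truncated rays are distinct vertices of degree one. Take the disjoint union of the $Y_e$. For consecutive terms $[e,\tau]$, $[e',\tau']$ of a sequence belonging to $w_i$, join the far end of the ray after $[e,\tau]$ to the far end of the ray before $[e',\tau']$ by a new path. This path spells $a(\tau+R+1)\cdots a(\tau'-R-1)$, and its length is chosen in the interval $(\ell_i,2\ell_i]$. As $w_i$ is cyclically reduced, the result $Y$ is a graph in our sense, and (a) holds.

A circuit which enters a new path runs through all of it. By $(*)$ it must then follow the track through the corresponding sequence. This is impossible, since that track stops at the far end of the ray after the last term. Any other circuit lies in some $Y_e$, so it winds around the cycle, and by $(*)$ it is the circuit through the closed step.
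\end{proof}

We call the circuits in (b) \emph{short}. If we twist an edge by a matrix, then all steps across that edge are affected. We now arrange for the effects on all of them but one to cancel.

Let $\Lambda$ be the free group on $\alpha_1,\beta_1,\ldots,\alpha_K,\beta_K$, and let $\gamma_0=\prod_\nu[\alpha_\nu,\beta_\nu]$. Let $\gamma_1,\ldots,\gamma_s$ be a list in which each of the $4K$ elements $\alpha_\nu^{\pm1},\beta_\nu^{\pm1}$ occurs exactly $\ell$ times. Given $i$ and $i'$, consider all pairs $(j,\tau)\ne(0,\tau_i)$ such that $0\le j\le s$ and $\tau$ is a position of $w_{i'}$ with $a(\tau)=a(\tau_i)^{\pm1}$. Give such a pair the \emph{weight} $\gamma_j^{\pm1}$, with the same sign.

These pairs, if there are any, can be ordered so that the product of their weights is $1$. Indeed, those with $j=0$ contribute $\gamma_0^b$ with $|b|\le\ell$. Among the other weights, each of $\alpha_\nu^{\pm1},\beta_\nu^{\pm1}$ occurs the same number of times, and at least $\ell$ times. So we can spell $\gamma_0^{-b}$ and arrange the rest in cancelling couples. Fix such an order for all $i,i'$.

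A \emph{switch of type $i$} is a tuple $(e_0,\ldots,e_s)$ of edges labelled $a(\tau_i)$, and its \emph{main step} is $[e_0,\tau_i]$. The chosen orders arrange its other steps $[e_j,\tau]$ in sequences, at most one for each $i'$. A \emph{system of switches} in a graph is a family of switches, with all their edges distinct, such that:
\begin{itemize}
\item Each of these sequences lies in order on a track, called a \emph{bypass}, which starts with its first term, ends with its last term, and makes no further step across an edge of any switch.
\item For given $i$ and $i'$, the spacing of the terms along the bypass is the same for all switches of type $i$.
\end{itemize}

\begin{lemma}\label{lem:twist}
Consider a complete graph on $n$ vertices with a system of switches, and suppose that all generators act as even permutations. Let $\sigma_i$ be the permutation induced by $w_i$, and let $\Omega_i$ be the set of initial vertices of the edges $e_0$ of the switches of type $i$. Then property (ii) of Proposition~\ref{prop:perm} holds.
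\end{lemma}

\begin{proof}
Choose homomorphisms $\varphi_i:\Lambda\to\SL(O^{\Omega_i})$ with $\varphi_i(\gamma_0)=A_i$. The switches of type $i$ are indexed by $\Omega_i$. For each $j$, their edges $e_j$ determine an identity block in the permutation matrix of the generator $a(\tau_i)$: its rows are their initial vertices and its columns are their terminal vertices. Replace this block by $\varphi_i(\gamma_j)$, for all $i$ and $j$. Different blocks of one matrix have disjoint rows and disjoint columns, so we obtain $\rho:F_d\to\SL_n(O)$.

The free module on the set of states is a sum of copies of $O^n$, one layer for each position. Let $\Theta$ be the operator which maps layer $\tau$ to layer $\tau+1$ by $\rho(a(\tau))$. Then $\rho(w_i)$ is the restriction of $\Theta^{\ell_i}$ to layer $\tau_i$.

Fix $i$ and $i'$. The corresponding bypasses, if there are any, are indexed by $\Omega_i$ and have a common length $T$. For $0\le t\le T$, their $t$-th states span a submodule $M_t\cong O^{\Omega_i}$ of a single layer. The operator $\Theta$ maps $M_{t-1}$ to $M_t$. Its matrix is the image under $\varphi_i$ of the weight of $(j,\tau)$ if the $t$-th steps are the steps $[e_j,\tau]$, and is the identity otherwise. So $\Theta^T:M_0\to M_T$ is given by the identity matrix. For $0<t<T$, replace the basis of $M_t$ by the image under $\Theta^t$ of the basis of $M_0$.

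No step occurs in two bypasses, or twice in one. Otherwise, going backwards, we would find a second occurrence of the first step of a bypass, contrary to the definition. Hence the interior states of all bypasses are distinct, and the steps entering and leaving such a state belong to its own bypass. We can therefore make the changes of basis for all $i,i'$ at once, without affecting any step outside the bypasses. In the new basis $\Theta$ sends each state to the next one, except that on the main steps of type $i$ it acts by $A_i$. Thus $\Theta^{\ell_i}$ acts on layer $\tau_i$ by $(A_i\oplus1)\sigma_i$.
\end{proof}

It remains to get a main step onto every circuit. We do this by exchanging edges, much as in the composition of coset diagrams \cite{Co}.

\begin{proof}[Proof of Proposition~\ref{prop:perm}]
Let $E$ consist of the following edges. For each $i$, take a switch of type $i$ whose edge $e_0$ is looped for $i$. For each generator $x$, take an $x$-edge $h_x$, called a \emph{hub}. For each step $[h_x,\tau]$, with $\tau$ a position of $w_i$, take two more switches of type $i$, with no looped edge, and form the three-term sequence
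\[
\text{main step of the first},\quad [h_x,\tau],\quad\text{main step of the second}.
\]
Apply Lemma~\ref{lem:wire} to these sequences together with the sequences of all the switches. We get a graph $Y$ with a system of switches. The bypasses and the short circuits cross no hub, and each short circuit contains a main step.

Attach trees of depth $\ell+1$ to $Y$ so that all vertices at distance at most $\ell$ from $Y$ have degree $2d$, and call the result $Y'$. Since a partial injection of a finite set extends to a permutation, we can make $Y'$ into a complete graph $X_0$ by adding edges between vertices at distance $\ell+1$ from $Y$. Call these edges \emph{spare}, and call a circuit \emph{long} if it is not short.

By Lemma~\ref{lem:wire}(b), a long circuit crosses a spare edge. Recording the spare edges that it crosses, with their directions, we get a non-empty word in the free group on the spare edges. This word is cyclically reduced. Otherwise, between two successive spare edges, the circuit would contain a non-trivial closed path in $Y'$ based at a vertex at distance $\ell+1$ from $Y$. As it does not backtrack, this path descends to $Y$ along $\ell+1$ edges and finally climbs back along the same edges. This contradicts $(*)$.

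Let $b$ be the number of long circuits of $X_0$. Free groups are torsion-free and residually finite, so the free group on the spare edges has a finite quotient $\Pi$, with $|\Pi|\ge2r+4$, in which each of these $b$ words has order at least $2b$. Let $X_1$ be the associated covering of $X_0$. Its vertices are the pairs $(v,\pi)$ with $\pi\in\Pi$; the edges of $Y'$ preserve $\pi$, and a spare edge multiplies $\pi$ by its image in $\Pi$. Thus $X_1$ consists of $|\Pi|$ copies of $Y'$ joined by spare edges. It has $|\Pi|$ hubs with each label, and at most $|\Pi|/2$ long circuits. Let $X_2$ be obtained from $X_1$ by adding one vertex with $d$ loops, which we regard as spare. This adds $r$ long circuits.

In each of $X_1$ and $X_2$ proceed as follows. Choose a spare edge on every long circuit. At most $|\Pi|-2$ edges are chosen, so we can pair them with distinct hubs having the same labels, and two hubs with each label are left over. Exchange the terminal vertices of the two edges in each pair. An exchange multiplies one generator by a transposition. So, by also exchanging two unused hubs where necessary, we can make all generators even. The switches, the bypasses and the short circuits are not affected.

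Now every circuit contains a main step. A circuit which avoids the new edges is an old circuit avoiding the chosen edges, so it is short. A step at position $\tau$ across a new edge shares its initial or its final state with the old step $[h,\tau]$, where $h$ is a hub of the exchanged pair. From that state, the track leading backwards, respectively forwards, to a main step is still present, because it lies in a copy of $Y$ and crosses no hub.

The two resulting graphs have $C-1$ and $C$ vertices for some $C$, and in both of them each $w_i$ has a fixed point. For $n\ge C^2$, some disjoint union of copies of them has exactly $n$ vertices, and it uses at least $n/C$ copies. Define $\sigma_i$ and $\Omega_i$ as in Lemma~\ref{lem:twist}. Then (i) holds by construction, and (ii) holds by that lemma.
\end{proof}

\section{Non-Power Words}\label{sec:nonpower}

For $g\in\GL_n(O)$, let $\mu(g)$ be the largest dimension of an eigenspace of $g$ over the algebraic closure of a residue field $O/\p$. If $O^n$ is generated by $k$ vectors as an $O[g]$-module, then $\mu(g)\le k$. The eigenspaces over the algebraic closure of the fraction field also have dimension at most $\mu(g)$: an eigenvalue $\lambda$ is integral over $O$, and the rank of $g-\lambda$ does not increase modulo a maximal ideal of $O[\lambda]$. Since $\mu(g)\ge1$, an inequality $\mu(g)\le\varepsilon n$ forces $n\ge1/\varepsilon$.

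\begin{thm}\label{thm:one}
(i) For every non-power $w$ there is $\varepsilon>0$ such that, for all $n$ and $O$, every $g\in\SL_n(O)$ with $\mu(g)\le\varepsilon n$ belongs to $w(\SL_n(O))$.

(ii) More generally, for separated words $w_1,\ldots,w_r$ there is $\varepsilon>0$ with the following property. If $g_1,\ldots,g_r\in\SL_n(O)$ satisfy $\mu(g_i)\le\varepsilon n$, then there is a homomorphism $\rho:F_d\to\SL_n(O)$ such that $\rho(w_i)$ is similar to $g_i$ for all $i$.
\end{thm}

Three lemmas are needed. The first is due to Dennis and Vaserstein \cite{DV}; we include a proof to show that the bound does not depend on $O$.

\begin{lemma}\label{lem:comm}
There is an absolute constant $K$ such that, for $m\ge3$, every element of $\SL_m(O)$ is a product of $K$ commutators.
\end{lemma}

\begin{proof}
Let $N^+$ and $N^-$ be the groups of unitriangular matrices which differ from $1$ only in the first row and only in the first column, respectively. Since the stable rank is at most two, we can multiply a given matrix on the left by an element of $N^-$ so that the last $m-1$ entries of its first column generate $O$. An element of $N^+$ then makes the top left entry equal to $1$. Hence $\SL_m(O)=N^-N^+N^-N^+\SL_{m-1}(O)$. As $\SL_{m-1}(O)$ normalizes $N^\pm$, induction shows that every element is a product of four unitriangular matrices and an element of $\SL_3(O)$. By (BG), the latter is a product of $L(A_2)$ elementary matrices, and each of these is a commutator.

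It remains to write a unitriangular matrix, say an upper one, as a product of five commutators. The elementary matrices in positions $(i,i+1)$, with $i\le m-2$ in a fixed class modulo $3$, lie in commuting copies of $\SL_3(O)$, so their product is a commutator. Allowing one more commutator for $i=m-1$, we are left with a matrix $u$ whose superdiagonal vanishes. Let $J$ be the unipotent Jordan block. The first rows of $(uJ-1)^j$, $0\le j<m$, form a unitriangular matrix which conjugates $uJ$ to $J$. So $u$ is a commutator.
\end{proof}

The second lemma is a well-known form of strong approximation.

\begin{lemma}\label{lem:avoid}
Let $I\subset O[t_1,\ldots,t_n]$ be an ideal whose zero set $Z$, over the algebraic closure of the fraction field, has dimension at most $n-2$. Call $v\in O^n$ good at $\p$ if some element of $I$ does not vanish at $v$ modulo $\p$. If for each maximal ideal $\p$ some vector is good at $\p$, then some vector is good at all $\p$.
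\end{lemma}

\begin{proof}
Take $a\in O^n\setminus Z$. It is good outside a finite set $T$ of maximal ideals. The lines joining $a$ to points of $Z$ lie in a proper subvariety, and congruence classes in $O^n$ are Zariski dense. So there is $b\in O^n\setminus\{a\}$, good at all $\p\in T$, such that the line $a+t(b-a)$ misses $Z$. The restrictions of the elements of $I$ to this line generate an ideal of $O[t]$ containing a non-zero $c\in O$. Choose $t\in O$ congruent to $1$ modulo the ideals in $T$, and to $0$ modulo the other maximal ideals containing $c$. Then $a+t(b-a)$ is good everywhere.
\end{proof}

A \emph{chain} for $g$ is a sequence of vectors $v,vg,\ldots,vg^{j}$ with $j\ge0$. We say that $g$ \emph{splits into $m$ chains} if $O^n$ has a basis which is the disjoint union of $m$ chains, and $g$ maps the last vector of each chain into the span of the $m$ first vectors. The next proof borrows from the normal forms of linear control theory (cf.\ \cite{Br}).

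\begin{lemma}\label{lem:chains}
For every integer $s\ge2$, each $g\in\GL_n(O)$ splits into at most $2n/s+2s^2\mu(g)$ chains.
\end{lemma}

\begin{proof}
Write $\mu=\mu(g)$ and $q=s^2$. Choose $v_1,\ldots,v_b$, with $b\ge0$ maximal, such that the $bq$ vectors $v_ag^j$, $0\le j<q$, are part of a basis. Let $U$ be their span. We claim that
\begin{equation}\label{eq:rest}
n-bq<q(\mu+1).
\end{equation}
Suppose not. Let $I$ be generated by the $q\times q$ minors of the matrix formed by the images of $v,vg,\ldots,vg^{q-1}$ in the free module $O^n/U$, viewed as polynomials in $v$. Over a field, $I$ vanishes at $v$ exactly when $vP(g)\in U$ for some non-zero polynomial $P$ of degree less than $q$. The kernel of $P(g)$ has dimension at most $(q-1)\mu$, so for a given $P$ these vectors form a subspace of dimension at most $bq+(q-1)\mu$. Letting $P$ vary in projective space, we see that the zero set of $I$ has dimension at most $bq+(q-1)(\mu+1)\le n-2$. Over a residue field with $Q$ elements, $I$ has at most $Q^{q+bq+(q-1)\mu}<Q^n$ zeros. By Lemma~\ref{lem:avoid} there is $v$ such that $v,\ldots,vg^{q-1}$ are a basis of a direct summand of $O^n/U$. Its complement is stably free, hence free. This contradicts the maximality of $b$ and proves \eqref{eq:rest}.

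For $1\le j\le q$ let $V_j$ be the module with basis $v_1g^{j-1},\ldots,v_bg^{j-1}$, and let $V_0$ be a free complement of $U$. We can arrange that
\begin{equation}\label{eq:shape}
V_0g\subset V_0\oplus V_1,\qquad (V_1\oplus\cdots\oplus V_{q-1})g\subset U.
\end{equation}
The second inclusion is clear. For the first, suppose that $V_0g\subset V_0\oplus\cdots\oplus V_j$ with $j\ge2$. For each basis vector $u$ of $V_0$, write the $V_j$-component of $ug$ as $yg$ with $y\in V_{j-1}$, and replace $u$ by $u-y$. This lowers $j$ by one, and we repeat.

The $U$-to-$U$ part of $g$ is a $q\times q$ array of $b\times b$ blocks, with identity blocks in positions $(i,i+1)$ and zeros above them. For $j\le i<q$, conjugate it by the block elementary matrix which has a block $B$ in position $(i+1,j)$. This subtracts $B$ in position $(i,j)$ and adds $B$ in position $(i+1,j+1)$. Any other position $(i',j')$ which changes has $i'-j'>i-j$. So we can treat the diagonals $i-j=0,1,\ldots,q-1$ in turn, and on each of them clear all blocks but one of our choice. On each diagonal we keep the unique position $(i,j)$ with $s\mid i$ and $j\le s$. These changes of basis preserve $V_0$ and all the modules $V_1\oplus\cdots\oplus V_j$, so \eqref{eq:shape} still holds.

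Now, for $1\le i\le q$ with $s\nmid i$, the matrix $g$ carries the basis of $V_i$ to that of $V_{i+1}$. If $s\mid i$, then $V_ig\subset V_0+\cdots+V_s+V_{i+1}$, where $V_{q+1}=0$. Regard the basis vectors of $V_0,\ldots,V_s$ as chains of length one. The remaining basis vectors form chains of length $s$ running through $V_{as+1},\ldots,V_{as+s}$, for $1\le a<s$. Thus $g$ splits into $(n-bq)+(2s-1)b$ chains. By \eqref{eq:rest} and $b\le n/s^2$, this is within the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
In (i) we may replace $w$ by a conjugate of $w^{\pm1}$, and the set $w(\SL_n(O))$ is invariant under similarity. So (i) is the case $r=1$ of (ii).

Take $K$ from Lemma~\ref{lem:comm} and $C$ from Proposition~\ref{prop:perm}. Put $s=4C^2$ and $\varepsilon=s^{-3}$. The hypothesis forces $n\ge s^3$, so the proposition provides $\sigma_i$ and $\Omega_i$, with $|\Omega_i|\ge n/C\ge3$. Fix $i$. By Lemma~\ref{lem:chains}, $g_i$ splits into $m\le n/C^2$ chains.

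Cut the cycles of $\sigma_i$ after each point of $\Omega_i$. This divides $\{1,\ldots,n\}$ into segments of length at most $C$, whose last points form $\Omega_i$ and whose first points form $\Omega_i\sigma_i$. At least $n/C$ segments have length one. We tile the $m$ chains by these segments, filling each chain from its beginning. First place the segments of length greater than one. While this is being done, more than $n/C\ge mC$ places are free, so some chain has room for the next segment. Then fill the remaining places with the segments of length one.

The tiling identifies the basis with $\{1,\ldots,n\}$. Under this identification $g_i$ agrees with $\sigma_i$ outside $\Omega_i$. A point of $\Omega_i$ is sent by $g_i$ either to the first point of the next segment in its chain, or into the span of the first vectors of the chains. In both cases its image lies in the span of $\Omega_i\sigma_i$. Hence $g_i$ is similar to $(A_i\oplus1)\sigma_i$ for an endomorphism $A_i$ of $O^{\Omega_i}$, and $\det A_i=1$ because $\sigma_i$ is even. Lemma~\ref{lem:comm} and Proposition~\ref{prop:perm}(ii) complete the proof.
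\end{proof}

We turn to products, where no assumption on the target matrix is needed.

\begin{thm}\label{thm:two}
Let $w_1$ be a non-power and let $w_2$ be a non-trivial word. There is $n_0$ such that $w_1(\SL_n(O))\cdot w_2(\SL_n(O))=\SL_n(O)$ for all $n\ge n_0$ and all $O$.
\end{thm}

\begin{thm}\label{thm:classes}
There is an absolute constant $\delta_0>0$ such that, if $g_1,g_2,g_3\in\SL_n(O)$ satisfy $\mu(g_i)\le\delta_0n$, then the product of their similarity classes is $\SL_n(O)$.
\end{thm}

Both theorems are deduced with the help of the next lemma.

\begin{lemma}\label{lem:shift}
For every $\varepsilon>0$ there is $\delta>0$ such that, if $g,z\in\GL_n(O)$ and $\mu(z)\le\delta n$, then $\mu(gy^{-1})\le\varepsilon n$ for some $y$ similar to $z$.
\end{lemma}

\begin{proof}
There are direct summands $0=W_0\subset\cdots\subset W_n=O^n$, with $W_j$ of rank $j$ and $W_jg\subset W_{j+1}$: build such a flag inductively over the fraction field, and intersect it with $O^n$. By Steinitz's theorem, a projective module of rank two has a direct summand in every ideal class. So for $2j+2\le n$ there is a free direct summand $E_j$ of rank $2j+1$ between $W_{2j}$ and $W_{2j+2}$. For larger $j$ put $E_j=O^n$. Then $E_jg\subset E_{j+2}$. The quotients $E_{j+1}/E_j$ are free, so there is a basis $f_1,\ldots,f_n$ adapted to the $E_j$. In this basis, $f_ig$ lies in the span of the $f_j$ with $j\le i+5$.

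Suppose that $z$ splits into $m$ chains. List their vectors one chain after another, and match this list with $f_1,f_7,f_{13},\ldots,f_2,f_8,\ldots,f_6,f_{12},\ldots$. We get a matrix $y$ similar to $z$ with $f_iy=f_{i+6}$ for all but at most $m+6$ indices $i$. For the non-exceptional $i$, and any scalar $\lambda$ in an extension of a residue field, the last non-zero coordinate of $f_i(y-\lambda g)$ is a $1$ in place $i+6$. So these vectors are independent, and $\dim\ker(y-\lambda g)\le m+6$. Every eigenspace of $gy^{-1}$ is such a kernel. By Lemma~\ref{lem:chains} we can therefore achieve
\[
\mu(gy^{-1})\le 2n/s+(2s^2+6)\mu(z).
\]
Choose $s$ large and then $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Write $w_2=u^k$ with $u$ a non-power and $k\ge1$. Let $c\in\SL_n(O)$ be a companion matrix, so that $\mu(c)=1$ and $\mu(c^k)\le k$. For large $n$, Theorem~\ref{thm:one} shows that $c$ is a value of $u$, so $c^k$ is a value of $w_2$. Given $g\in\SL_n(O)$, Lemma~\ref{lem:shift} provides, for large $n$, a matrix $y$ similar to $c^k$ such that Theorem~\ref{thm:one} applies to $w_1$ and $gy^{-1}$. Then $g=(gy^{-1})y$ is the required factorization.
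\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
Let $\varepsilon$ be the constant of Theorem~\ref{thm:one}(ii) for $x_1,x_2,x_1x_2$, let $\delta$ be given by Lemma~\ref{lem:shift}, and put $\delta_0=\min(\varepsilon,\delta)$. Given $g\in\SL_n(O)$, choose $y$ similar to $g_3$ with $\mu(gy^{-1})\le\varepsilon n$. Applying Theorem~\ref{thm:one}(ii) to $g_1,g_2,gy^{-1}$ and conjugating $\rho$, we write $gy^{-1}$ as a product of matrices similar to $g_1$ and $g_2$.
\end{proof}

\section{General Words}\label{sec:general}

We can now state the main result.

\begin{thm}\label{thm:three}
For any non-trivial words $w_1,w_2,w_3$ there is $n_0$ with the following property. If $G$ is a simple, simply connected Chevalley group of rank at least $n_0$, and $O$ is a ring of $S$-integers in a global field, then
\[
w_1(G(O))\cdot w_2(G(O))\cdot w_3(G(O))=G(O).
\]
\end{thm}

Some bound on the rank is unavoidable, because for a fixed $G$ the words could be laws of $G(\F_2)$. The number of factors cannot be lowered either. As in \cite{LST2}, the obstruction comes from the center.

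\begin{proposition}\label{prop:sharp}
If $n\equiv2\pmod4$, then $-1$ is not a product of two eighth powers in $\SL_n(\Z)$, and hence not in $\Sp_n(\Z)$.
\end{proposition}

\begin{proof}
Otherwise $x^8=-y^8$ for some $x,y\in\GL_n(\F_3)$. Raising $x$ and $y$ to a common odd power, we may assume that their orders are powers of $2$. Then they are semisimple, and
\[
\F_3^n=\ker(x^8-1)\oplus\im(x^8-1)=\ker(y^8+1)\oplus\im(x^8-1).
\]
The eigenvalues of $y$ on the first summand, and of $x$ on the second, have order divisible by $16$. Since $3$ has order $4$ modulo $16$, their degrees over $\F_3$ are divisible by $4$. So $4\mid n$.
\end{proof}

As $x_1^8x_2^8$ is a non-power, this also shows that two factors are needed in Theorem~\ref{thm:two}, and that Theorem~\ref{thm:one} fails without a hypothesis on $g$.

For $\SL_n$, Theorem~\ref{thm:three} will follow at once from Theorem~\ref{thm:two}. The other classical groups require two preliminary results. Let $G$ have type $B_n$, $C_n$ or $D_n$. Its roots are $\pm\chi_i\pm\chi_j$ for $i\ne j$, together with $\pm\chi_i$ in type $B$ and $\pm2\chi_i$ in type $C$. We put $\chi_{-i}=-\chi_i$ and denote the root elements by $x_\alpha(\xi)$.

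Fix $m$ with $5\le m\le n$, and define the \emph{degree} of a root to be the sum of its first $m$ coordinates. The roots $\chi_i-\chi_j$ with $1\le i,j\le m$ generate a subgroup $H\cong\SL_m(O)$ of $G(O)$. Let $U^+$ and $U^-$ be generated by the root subgroups of positive and of negative degree. They are the $O$-points of the unipotent radicals of two opposite parabolic subgroups, and $H$ normalizes them. Put $Q^\pm=HU^\pm$.

\begin{proposition}\label{prop:five}
For every $t$ there is $m_0$ such that, if $m\ge m_0$ and $n-m\le t$, then $G(O)=Q^+Q^-Q^+Q^-Q^+$.
\end{proposition}

The proof combines the rank reduction of Stein \cite{St} with the interleaving of unipotent factors used in \cite{DV} and \cite{Ta}.

\begin{proof}
For $1\le j\le m-3$, let $G_j\subset G(O)$ be the group of $O$-points of the simply connected subgroup whose roots involve only $\chi_j,\ldots,\chi_n$. Let $Q_j^\pm$ be generated by those root subgroups of $G_j$ which lie in $H$ or in $U^\pm$. Let $N_j^+$ and $N_j^-$ be generated by the root subgroups of $G_j$ for which the coefficient of $\chi_j$ is positive and negative, respectively. For $j\le m-4$, the group $Q_j^\pm$ contains $N_j^\pm$ and $Q_{j+1}^\pm$, and $G_{j+1}$ normalizes $N_j^\pm$.

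We first show that
\begin{equation}\label{eq:reduce}
G_j=Q_j^+N_j^-G_{j+1}N_j^+\qquad(j\le m-4).
\end{equation}
Renumbering, we may take $j=1$. Let $G$ act on the left on its natural module, with weight basis $f_{\pm1},\ldots,f_{\pm n}$ and, in type $B$, also $f_0$. For $a\ne\pm b$, the element $x_{\chi_a-\chi_b}(\xi)$ adds $\pm\xi v_b$ to the coordinate $v_a$ of a vector $v$, and adds $\pm\xi v_{-a}$ to $v_{-b}$. By the Chevalley--Matsumoto decomposition (\cite{Ma}, \cite[\S1]{St}), if the coefficient of $f_1$ in $gf_1$ is $1$, then $g\in N_1^-G_2N_1^+$. So, given $g\in G_1$, it is enough to move $v=gf_1$ by $Q_1^+$ until $v_1=1$.

Modulo any maximal ideal, a vector in the orbit of $f_1$ has a non-zero coordinate $v_i$ with $i\ne0$, since it is unimodular and, in type $B$, isotropic for the form $v_0^2+\sum_{i>0} v_iv_{-i}$. As $m\ge3$, every vector of $O^m$ is annihilated by a unimodular linear form, so we can use $H$ to make $v_{-1}=0$. If $v_1=0$, a suitable $x_{\chi_1-\chi_i}(1)$ with $|i|\ge2$ makes $v_1\ne0$. Next apply $x_{\chi_2+\chi_3}(\xi)$, followed by $\prod_{|i|\ge3}x_{\chi_2-\chi_i}(\xi_i)$. This does not change $v_1$. Modulo a maximal ideal containing $v_1$, the parameters can be chosen to make $v_2$ non-zero. Indeed, if $v_2\ne0$ already, take them all to be zero. If $v_2=0$ and $v_i\ne0$ for some $|i|\ge3$, take $\xi_i=1$ and the others zero. In the remaining case $v_{-2}\ne0$, and we take $\xi=\xi_3=1$ and the others zero. By the Chinese remainder theorem we can thus make $v_1$ and $v_2$ generate $O$. An element of $\SL_2(O)\subset H$ then makes $v_1=1$, which proves \eqref{eq:reduce}.

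Since $Q_{j+1}^+$ normalizes $N_j^-$, descending induction on $j$ gives $G_j=Q_j^+Q_j^-G_{m-3}Q_j^+$. In particular,
\begin{equation}\label{eq:middle}
G(O)=Q^+Q^-G_{m-3}Q^+.
\end{equation}

Next we show that, for $j\le m-4$, every root element $x_\alpha(\xi)$ of $G_{j+1}$ lies in $N_j^-N_j^+N_j^-N_j^+$. The root $\alpha$ has the form $\chi_a+\chi_b$, $\chi_a$ or $2\chi_a$, where $|a|,|b|>j$ and $a\ne\pm b$. Put $\beta=\chi_a-\chi_j$, and let $\gamma$ be $\chi_j+\chi_b$, $\chi_j$ or $2\chi_j$ accordingly. In each case the Chevalley commutator formula gives
\[
x_\beta(1)x_\gamma(\xi)x_\beta(-1)x_\gamma(-\xi)=x_\alpha(\pm\xi)\,x_{\chi_a+\chi_j}(\xi')
\]
for some $\xi'\in O$. The last factor belongs to $N_j^+$, so the assertion follows.

Put $Z_j=Q_j^-Q_j^+Q_j^-Q_j^+$. The four factors of an element of $Z_{j+1}$ normalize $N_j^\pm$, so
\[
N_j^-N_j^+N_j^-N_j^+\cdot Z_{j+1}\subset (N_j^-Q_{j+1}^-)(N_j^+Q_{j+1}^+)(N_j^-Q_{j+1}^-)(N_j^+Q_{j+1}^+)\subset Z_j.
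\]
Starting from $1\in Z_{m-3}$, we see that every product of $m-4$ root elements of $G_{m-3}$ lies in $Z_1$. The rank of $G_{m-3}$ is between $4$ and $t+4$. So by (BG) we have $G_{m-3}\subset Q^-Q^+Q^-Q^+$ once $m$ is large in terms of $t$. Substituting this in \eqref{eq:middle} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:coset}
Let $h(t)=(t^2-1)^{2b}+t^{2b+1}$ with $b\ge1$. If $c\in H$ satisfies $h(c)=0$ as an $m\times m$ matrix, then all elements of $U^+c$ and of $U^-c$ are conjugate to $c$ in $G(O)$.
\end{lemma}

\begin{proof}
Suppose that $\eta$ and $\eta^{-1}$ are both roots of $h$ in some field. Then
\[
0=h(\eta)-\eta^{4b}h(\eta^{-1})=\eta^{2b-1}(\eta^2-1),
\]
so $\eta^2=1$ and $h(\eta)=\eta\ne0$, which is absurd. Thus, in any characteristic, neither a root of $h$ nor a product of two roots is equal to $1$.

The roots of degree two generate a central subgroup $U_2$ of $U^+$. Both $U^+/U_2$ and $U_2$ are free $O$-modules on which $\SL_m$ acts linearly. The weights are of the form $\chi_i$ on the first and $\chi_i+\chi_j$ on the second, with $1\le i,j\le m$. So on each of them $1-c$ is invertible modulo every maximal ideal, and hence invertible. Given $u\in U^+$, we can therefore solve $ycy^{-1}c^{-1}=u$ with $y\in U^+$, first modulo $U_2$ and then exactly. The argument for $U^-$ is the same.
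\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
We take $n_0>8$, so that $G$ is classical. If $G$ has type $A$, write $w_1$ and $w_2$ in disjoint sets of variables. Their product is then a non-power, and Theorem~\ref{thm:two} applies to $w_1w_2$ and $w_3$.

Let $G$ have type $B_n$, $C_n$ or $D_n$. Write $w_i=r_i^{k_i}$ with $r_i$ a non-power and $k_i\ge1$, and put $k=k_1k_2k_3$. Choose $b$ such that $1/(4b)$ is smaller than $\delta_0$ and than the constants attached to $r_1,r_2,r_3$ by Theorem~\ref{thm:one}(i). Let $m$ be the largest multiple of $4bk$ not exceeding $n$. For $n$ large in terms of the words, Proposition~\ref{prop:five} applies.

Let $h$ be as in Lemma~\ref{lem:coset}. The polynomial $h(t^k)$ is monic of even degree $4bk$ and has constant term $1$. So the direct sum $z$ of $m/(4bk)$ copies of its companion matrix lies in $H$. The matrix $c=z^k$ is similar to the direct sum of $m/(4b)$ companion matrices of $h$. Hence $h(c)=0$ and
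\[
\mu(z^{k/k_i})\le\mu(c)=m/(4b).
\]
By Theorem~\ref{thm:one}, $z^{k/k_i}\in r_i(H)$, and so $c\in w_i(H)$ for $i=1,2,3$. It is now enough to show that every $g\in G(O)$ is a product of three conjugates of elements of $H$ similar to $c$.

By Proposition~\ref{prop:five}, after conjugating $g$ we may assume that $g\in Q^+Q^-Q^+Q^-$. Thus
\[
g=u_1u_2u_3u_4\,a,\qquad u_1,u_3\in U^+,\quad u_2,u_4\in U^-,\quad a\in H.
\]
By Theorem~\ref{thm:classes}, $a=c_1c_2c_3$ with each $c_i$ similar to $c$. Then
\[
g=\Big(u_1(u_2c_1)u_1^{-1}\Big)\cdot\Big(u_1(c_1^{-1}u_3c_1)\,c_2\Big)\cdot\Big((c_1c_2)^{-1}u_4(c_1c_2)\,c_3\Big).
\]
The first factor is conjugate to an element of $U^-c_1$, the second lies in $U^+c_2$, and the third lies in $U^-c_3$. By Lemma~\ref{lem:coset} they are conjugate to $c_1$, $c_2$ and $c_3$.
\end{proof}

Finally we return to the groups considered in \cite{AGKS}. In large rank, no prime has to be excluded.

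\begin{corollary}
Let $w_1,w_2,w_3$ and $G$ be as in Theorem~\ref{thm:three}. Then $w_1(\Gamma)w_2(\Gamma)w_3(\Gamma)=\Gamma$ for $\Gamma=G(\widehat{\Z})$, and for $\Gamma=G(\Z_p)$ with $p$ any prime.
\end{corollary}

\begin{proof}
The left-hand side is compact and contains the dense subgroup $G(\Z)$.
\end{proof}

\begin{remark}
By \cite[Theorem 2.4]{AGKS}, for large $p$ two word values suffice for the elements of $G(\Z_p)$ which are not central modulo $p$. For $\SL_n(O)$ and arbitrary non-trivial $w_1,w_2$, Theorem~\ref{thm:one} gives such a statement for all $g$ with $\mu(g)\le\varepsilon n$. We do not know whether it holds for all $g$ which are non-scalar modulo every prime.
\end{remark}

\begin{thebibliography}{AGKS}

\bibitem[AGKS]{AGKS} N. Avni, T. Gelander, M. Kassabov and A. Shalev, Word values in $p$-adic and adelic groups, Bull. London Math. Soc. 45 (2013), 1323--1330.

\bibitem[AM]{AM} N. Avni and C. Meiri, Words have bounded width in $\SL(n,\Z)$, Compositio Math. 155 (2019), 1245--1258.

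\bibitem[Br]{Br} P. Brunovsk\'y, A classification of linear controllable systems, Kybernetika 6 (1970), 173--188.

\bibitem[CK]{CK} D. Carter and G. Keller, Bounded elementary generation of $\SL_n(\mathcal O)$, Amer. J. Math. 105 (1983), 673--687.

\bibitem[Co]{Co} M. Conder, Generators for alternating and symmetric groups, J. London Math. Soc. 22 (1980), 75--86.

\bibitem[DV]{DV} R. K. Dennis and L. N. Vaserstein, On a question of M. Newman on the number of commutators, J. Algebra 118 (1988), 150--161.

\bibitem[Gv]{Gv} P. Gvozdevsky, Verbal width in arithmetic Chevalley groups, arXiv:2401.02934.

\bibitem[HLS]{HLS} C. Y. Hui, M. Larsen and A. Shalev, The Waring problem for Lie groups and Chevalley groups, Israel J. Math. 210 (2015), 81--100.

\bibitem[KPV]{KPV} B. Kunyavski\u\i, E. Plotkin and N. Vavilov, Uniform bounded elementary generation of Chevalley groups, arXiv:2307.15756.

\bibitem[LST1]{LST1} M. Larsen, A. Shalev and P. H. Tiep, The Waring problem for finite simple groups, Ann. of Math. 174 (2011), 1885--1950.

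\bibitem[LST2]{LST2} M. Larsen, A. Shalev and P. H. Tiep, Waring problem for finite quasisimple groups, Int. Math. Res. Not. (2013), 2323--2348.

\bibitem[Ma]{Ma} H. Matsumoto, Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es, Ann. Sci. \'Ecole Norm. Sup. 2 (1969), 1--62.

\bibitem[ST]{ST} J. Schneider and A. Thom, Word images in symmetric and classical groups of Lie type are dense, arXiv:1802.09289.

\bibitem[Se]{Se} D. Segal, Words: notes on verbal width in groups, London Math. Soc. Lecture Note Series 361, Cambridge University Press, 2009.

\bibitem[Sta]{Sta} J. R. Stallings, Topology of finite graphs, Invent. Math. 71 (1983), 551--565.

\bibitem[St]{St} M. R. Stein, Stability theorems for $K_1$, $K_2$ and related functors modeled on Chevalley groups, Japan. J. Math. 4 (1978), 77--108.

\bibitem[Ta]{Ta} O. I. Tavgen, Bounded generation of Chevalley groups over rings of algebraic $S$-integers, Math. USSR Izv. 36 (1991), 101--128.

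\end{thebibliography}

\end{document}
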